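\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}

\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hN}{\widehat{N}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hm}{hm}
\DeclareMathOperator{\supp}{supp}

\title[Continuum limits of long-range DLA]{Long-range diffusion limited aggregation: continuum limits in the transient case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We pass to the continuum in diffusion-limited aggregation generated by a transient walk with long jumps. The range of tail exponents is $\frac12<\alpha<1$ on the line, and includes walks of finite variance when $d\ge3$. We show that the rescaled growth process is tight, and that every limit solves a stochastic growth equation driven by harmonic measure. We compute the Hausdorff dimension of the limits, show that their present state determines their past, and show that harmonic measure has, on average, a strictly smaller dimension. Uniqueness of the limit remains open.
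\end{abstract}

\maketitle

\section{Introduction}

In diffusion-limited aggregation (DLA) a set is grown from a seed, one particle at a time. A random walker arrives from infinity, and when it first tries to step onto the set it is glued at the site it was stepping from. Since Witten and Sander \cite{WS} it has been expected that, seen from afar, the result is a random fractal growing according to its own harmonic measure. For simple random walk nothing of the kind is known: see Kesten \cite{K87,K90} for upper bounds on the radius, and Dembo and Junge \cite{DJ} for the present state of the problem. Continuum analogues have been built on random surfaces, as subsequential limits \cite{MS}. In the plane there are conformal models whose limits are discs, slits or SLE curves \cite{NT,STV,H}.

Our subject is the long-range model of Amir, Angel, Benjamini and Kozma \cite{I}. They ask whether the aggregate $A_n$ has a scaling limit, and propose three things to follow: the set, the uniform measure on it, and its harmonic measure. For transient walks on $\Z$ with tail exponent $\alpha$, Amir, Angel and Kozma \cite{II} found the growth exponent when $\alpha<\frac13$. For $\frac12<\alpha<1$ they placed the diameter between $n^{2+o(1)}$ and $n^{2/(\alpha(2-\alpha))+o(1)}$. We construct continuum limits throughout this second range, and in its analogue in every dimension.

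Let $S$ be a random walk on $\Z^d$ whose step distribution satisfies
\[
p_x=p_{-x}>0,\qquad p_x=(1+o(1))J(x),\qquad J(x)=c_0|x|^{-d-\alpha}.
\]
(The value of $p_0$ has no effect on $A_n$.) Put
\[
\sigma=\min(\alpha,2),\qquad \gamma=\frac{d+\alpha-\sigma}{2},\qquad \theta=\alpha-\gamma=\gamma-(d-\sigma).
\]
We assume throughout that $\alpha\ne2$, that $\sigma<d$, which is transience, and that $0<\theta<1$. If $X$ denotes the limit of $S_{\lfloor R^\sigma t\rfloor}/R$, this leaves two cases:
\[
\begin{array}{l|l|l}
\text{range}&X&\gamma\\ \hline
d\le3,\quad d/2<\alpha<\min(d,2)&\text{$\alpha$-stable process}&d/2\\
d\ge3,\quad \max(d-2,2)<\alpha<d&\text{Brownian motion}&(d+\alpha-2)/2
\end{array}
\]
Let $g$ be the Green function of $X$. For a compact $K\subset\R^d$, let $e_K$ be its equilibrium measure and $h_K=1-g*e_K$ the probability of escaping from it. The mass of $e_K$ is the capacity, and $e_K/\capa K$ is harmonic measure from infinity.

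\begin{defn*}
A \emph{continuum DLA} consists of compact sets $(K_t)_{t\ge0}$, measures $(\mu_t)_{t\ge0}$ and a point process $\Pi$ on $E=[0,\infty)\times\{(a,x)\in\R^d\times\R^d:a\ne x\}$, such that
\begin{enumerate}
\item[(C1)] $K_t$ is the closure of $\{0\}\cup\{x:(s,a,x)\in\Pi\text{ for some $a$ and some }s\le t\}$;
\item[(C2)] $\mu_t=\int_0^te_{K_s}\,ds$, and $\mu_t\ne0$ for $t>0$;
\item[(C3)] in its own filtration, $\Pi$ has compensator $J(x-a)\,h_{K_t}(x)\,\mu_t(da)\,dx\,dt$.
\end{enumerate}
\end{defn*}

In words, mass lands according to harmonic measure. Each bit of mass throws out seeds, a seed is kept if it can escape to infinity, and the set is the closure of the seeds that were kept. No particle size appears.

Let $A(t)$ be the aggregate in continuous time, with particles arriving at a rate equal to the capacity (see \S\ref{sec:defs}). The \emph{parent} of a particle is the site it tried to step onto. Set
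\[
K^R_t=R^{-1}A(R^\theta t),\qquad \mu^R_t=R^{-\gamma}\sum_{x\in K^R_t}\delta_x,
\]
and let $\Pi^R$ have a point $(t/R^\theta,a/R,x/R)$ for each particle $x$ glued at time $t$ to a parent $a$. For $K^R$ we use the Skorokhod topology over the Hausdorff metric, for $\mu^R$ locally uniform weak convergence, and for $\Pi^R$ the vague topology on $E$.

\begin{thm}\label{T:limit}
Every sequence $R\to\infty$ has a subsequence along which $(K^R,\mu^R,\Pi^R)$ converges in law. Any limit $(K,\mu,\Pi)$ has the following properties.
\begin{enumerate}
\item\label{c:eq} It is a continuum DLA.
\item\label{c:dim} Almost surely, for all $t>0$, the Hausdorff and Minkowski dimensions of $K_t$ equal $\gamma$.
\item\label{c:past} Almost surely, $\mu_T$ determines $(K_t,\mu_t)_{t<T}$. Indeed $T=g*\mu_T(0)$, the function $g*\mu_t$ is the least potential majorizing $g*\mu_T-(T-t)$, and $K_t=\bigcap_{s>t}\supp\mu_s$.
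\item\label{c:n} Let $t_1$ be the time at which $\mu_t$ has mass $1$, and let $n=\lfloor R^\gamma\rfloor$. Then $R^{-1}A_n$, together with its uniform probability measure, converges in law to $(K_{t_1},\mu_{t_1})$.
\item\label{c:hm} In a suitable coupling, almost surely, the rescaled capacity and harmonic measure of $A(R^\theta t)$ converge to those of $K_t$ for all but countably many $t$.
\end{enumerate}
Moreover, there is a continuum DLA satisfying (\ref{c:dim}) and (\ref{c:past}) whose law is invariant under multiplying space by $\lambda$, time by $\lambda^\theta$ and mass by $\lambda^\gamma$, for every $\lambda>0$.
\end{thm}

On the line the limits have dimension $\frac12$ for all $\frac12<\alpha<1$, and $\diam A_n$ is of the order $n^2$ conjectured in \cite{I,II}. In $\R^3$ we get self-similar growth processes driven by classical Newtonian harmonic measure, of any dimension between $\frac32$ and $2$. The ends of our range are familiar. On the line $\theta=0$ is the transition at $\alpha=\frac12$ predicted in \cite{II}, and in the Brownian case $\theta=1$ is the dimension $d-1$ of Ball and Witten \cite{BW}.

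A second expected feature of DLA is that growth takes place on a part of the aggregate of lower dimension. For a probability measure $m$ define its entropy at resolution $r$ by
\[
H_r(m)=\int\log\frac1{m(B(x,r))}\,m(dx),
\]
and let $\underline{\dim}(m,x)=\liminf_{r\to0}\log m(B(x,r))/\log r$. Write $\hm_j$ for the harmonic measure of $A_j$.

\begin{thm}\label{T:drop}
There are constants $c,C>0$ such that for all $n$ and all $1\le r\le n^{1/\gamma}$,
\begin{equation}\label{eq:drop}
\frac1n\sum_{j=1}^n\E H_r(\hm_j)\le(\gamma-c)\log\frac{n^{1/\gamma}}r+C.
\end{equation}
Every limit in Theorem~\ref{T:limit} satisfies
\[
\E\int_0^{t_1}\!\!\int\underline{\dim}(e_{K_t},x)\,e_{K_t}(dx)\,dt\le\gamma-c.
\]
\end{thm}

The last integral is against a probability measure. In contrast $\mu_t$, which is the time integral of the measures $e_{K_s}$, has local dimension at least $\gamma$ at every point. A drop in dimension is known for connected planar sets of dimension above one \cite{M} and for self-similar Cantor sets \cite{C}, but it can fail for regular sets of small dimension \cite{DJJ}. Here it comes from the dynamics.

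Let us say plainly what is missing. We do not prove that the limit is unique, so the question of \cite{I} is answered only along subsequences. The growth is of Hele-Shaw type, run in the unstable direction, and we have no way of comparing two solutions. Theorem~\ref{T:drop} is a statement about averages, not about almost every point. The cases $\theta\le0$ and $\theta\ge1$, and recurrent walks, are not treated.

\subsection{Proof ideas}

We integrate the escape probability of a site over time, and call the result the \emph{odometer}. It is a local clock, and its Laplacian is the deposited mass. This is the mechanism that links internal DLA to the obstacle problem in Levine and Peres \cite{LP}.

Suppose that after a particle arrives, the clocks at distance $r$ from it advance by $u$. Then about $ur^{d-\sigma}$ particles have been deposited nearby, and they have made about
\[
ur^{d-\sigma}\cdot r^{-\alpha}u=(u/r^\theta)^2
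\]
jumps of length $r$. If $u\gg r^\theta$ these jumps land densely, and each of them stops the clocks close to it. So the clocks should stop at $u\approx r^\theta$. To make this a proof we examine the place where $u/r^\theta$ is largest, a device common in the theory of free boundaries \cite{PSU}. The picture of long jumps founding new aggregates at every scale is from \cite{II}. There the new aggregates are coupled to independent copies, which requires $\alpha<\frac13$. We need no independence.

The outcome is a H\"older bound for the odometer, valid for every initial configuration. This is what identifies the limit. Capacity is not continuous in the Hausdorff metric, so a priori the limit set could be far more absorbing than the discrete one. But a uniform limit of odometers still stops on the limit set, and that forces (C2).

We also show that a family of particles related by jumps shorter than $\rho$ never spreads much beyond distance $\rho$. The argument is Kesten's counting of paths \cite{K87}, carried out at the worst scale. Such families are nested, and they give Theorem~\ref{T:drop}. A young family has few subfamilies, and these cannot absorb much mass. So at each scale the position of a particle reveals something about its time of arrival. Adding a fixed gain over all scales is in the spirit of Bourgain \cite{Bo}.

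\subsection{A route through the paper}

Section~\ref{sec:defs} collects facts about the walk and defines the process. Section~\ref{sec:ineq} contains the estimates, and a reader with time for one proof should choose that of Proposition~\ref{P:holder}. Sections~\ref{sec:limit} and~\ref{sec:drop} prove the two theorems. They are independent of each other, except for the last paragraph of the paper.

\subsection{Notations}

Constants $C$ and $c$ depend only on the walk, unless a subscript says otherwise, and may change from line to line. $B(x,r)$ is the closed Euclidean ball. A \emph{dyadic cube} is a set $2^kz+\{0,\dots,2^k-1\}^d$ with $k\ge0$ and $z\in\Z^d$. Let $G(x)=\sum_{k\ge0}\P(S_k=x)$. For real $r\ge1$ put
\[
P_r(x)=\P(S_{\lceil r^\sigma\rceil}=x),\qquad G_r(x)=\sum_{0\le k<\lceil r^\sigma\rceil}\P(S_k=x),\qquad q_r(x)=\frac{r^\alpha}{(r+|x|)^{d+\alpha}}.
\]

The function $g$ is a Riesz kernel of order $\sigma$, after a linear change of variables when $\sigma=2$. We use the following facts about it \cite{La,BG}. A finite measure is determined by its potential. The potential $g*e_K$ is at most $1$, and equals $1$ on $K$ outside a polar set. Measures of finite energy do not charge polar sets. Finally there is the \emph{domination principle}: if $m$ has finite energy and $g*m\le g*m'$ holds $m$-almost everywhere, then it holds everywhere.

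\section{The walk and the gluing measure}\label{sec:defs}

For $\alpha<2$ the following bounds are contained in \cite{BL}. We give a short proof that covers both cases.

\begin{lemma}\label{L:walk}
For $r\ge1$ we have $P_r\le Cq_r$, and $P_r(x)\ge cr^{-d}$ when $|x|\le r$. Further, $G_r(x)\le Cr^{\sigma+\alpha}|x|^{-d-\alpha}$ for $x\ne0$, and $G(x)=(1+o(1))g(x)$ as $|x|\to\infty$. In particular $G(x)\le C(1+|x|)^{\sigma-d}$.
\end{lemma}

\begin{proof}
The local limit theorem \cite{Rv} says that $k^{d/\sigma}\P(S_k=x)-f(x/k^{1/\sigma})\to0$ uniformly in $x$, where $f$ is the bounded, continuous and positive density of $X_1$. Since $p>0$, this gives the lower bound and also $P_r\le Cr^{-d}$.

Let $|x|>r$ and $k=\lceil r^\sigma\rceil\ge2$. Paths to $x$ with a step longer than $\delta|x|$ have probability at most $k\max_{|y|>\delta|x|}p_y\le C_\delta r^\alpha|x|^{-d-\alpha}$. On any other path to $x$, one half of the steps has a sum of length at least $|x|/2$, and the other half must then have a prescribed sum, which costs $Cr^{-d}$. Bennett's inequality says that a sum of independent centred variables bounded by $b$, with total variance $v$, exceeds $w$ with probability at most $(ev/wb)^{w/b}$. We apply it to each coordinate of the truncated steps, with $b=\delta|x|$, $w=|x|/2\sqrt d$ and $v\le Ckb^{2-\sigma}$. For small $\delta$ the result is at most $C(r/|x|)^{d+\alpha}$. Hence $P_r\le Cq_r$, and summing gives the bound on $G_r$.

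In the sum defining $G(x)$, the terms with $k\le\delta|x|^\sigma$ or $k\ge|x|^\sigma/\delta$ therefore contribute at most $C\delta^c|x|^{\sigma-d}$. The local limit theorem applies to the others.
\end{proof}

For a finite $A\subset\Z^d$, let $h_A(x)$ be the probability that the walk from $x$ avoids $A$ at all times $k\ge0$. Put $e_A=p*h_A-h_A$. This is a measure on $A$, with $e_A(a)=\sum_xp_{x-a}h_A(x)$ and total mass $\capa A$. Decomposing according to the last visit to $A$ gives $h_A=1-G*e_A$. By Lemma~\ref{L:walk}, $G(x+a)/G(x)\to1$, so by \cite[\S2]{II} a walker from infinity is glued at $x$, with parent $a\in A$, with probability
\[
p_{x-a}h_A(x)/\capa A.
\]
One may also take this as the definition of the model. The law of the parent is the harmonic measure $e_A/\capa A$.

As in \cite[\S4]{II} we use continuous time. For each $a\in A(t)$ and each $x$, the site $x$ is added as a child of $a$ at rate $p_{x-a}h_{A(t)}(x)$. We call this a \emph{jump} of length $|x-a|$. The total rate is $\capa A(t)\le|A(t)|$, so there is no explosion. Let $\tau_a$ be the arrival time of $a$, with $\tau_a=0$ for $a\in A(0)$, and let $A(\infty)=\bigcup_tA(t)$. When $A(0)=\{0\}$, the $n$th particle arrives at a time $\tau(n)$, and $A_n=A(\tau(n))$. We have $\tau(j+1)-\tau(j)=E_j/\capa A_j$, where the $E_j$ are standard exponential variables, independent of each other and of the sequence of particles and parents.

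The odometer and the deposited mass are
\[
U_{s,t}=\int_s^th_{A(v)}\,dv,\qquad \nu_{s,t}=\int_s^te_{A(v)}\,dv.
\]
Thus
\begin{equation}\label{eq:odo}
U_{s,t}=(t-s)-G*\nu_{s,t},\qquad U_{s,t}=0\text{ on }A(s).
\end{equation}

\section{Inequalities}\label{sec:ineq}

In this section $A(0)$ is an arbitrary finite non-empty set, and no constant depends on it.

\subsection{General inequalities for the odometer}

\begin{lemma}\label{L:sub}
Let $(W,\nu)$ be either $(h_A,e_A)$ or $(U_{s,t},\nu_{s,t})$. For all $x$ and $r\ge1$,
\begin{gather}
P_r*W=W+G_r*\nu,\label{eq:riesz}\\
\max_{B(x,r)}W\le C\,q_r*W(x),\qquad \nu(B(x,r))\le Cr^{d-\sigma}q_r*W(x).\label{eq:sub}
\end{gather}
\end{lemma}

\begin{proof}
Iterating $p*W=W+\nu$ gives \eqref{eq:riesz}. By Lemma~\ref{L:walk}, $P_r*W\le Cq_r*W(x)$ throughout $B(x,2r)$, and the first inequality follows. For the second, sum $G_r*\nu\le P_r*W$ over $B(x,2r)$. Each site of $B(x,r)$ is counted with weight at least $\sum_{k<r^\sigma}\P(|S_k|\le r)\ge cr^\sigma$.
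\end{proof}

Our estimates will be uniform in position and scale, up to a logarithm. Fix a reference scale $L\ge1$ and put
\[
\Lambda(x,r)=\log\Big(e+\frac rL+\frac Lr+\frac{|x|}L\Big).
\]
This weight varies slowly:
\begin{equation}\label{eq:slow}
\Lambda(x',r')\le C\Lambda(x,r)\log\Big(2+\frac{r'}r+\frac r{r'}+\frac{|x-x'|}r\Big).
\end{equation}
Since $0<\theta<\alpha$, it follows that if $W(a)=0$ and $W(z)\le\kappa|z-a|^\theta\Lambda(a,|z-a|)$ for all $z\ne a$, then
\begin{equation}\label{eq:avg}
q_r*W(a)\le C\kappa r^\theta\Lambda(a,r)\qquad\text{for all }r\ge1.
\end{equation}

\subsection{The odometer and DLA}

For a dyadic cube $Q$ with corner $x$ and side $r$, write $\Lambda(Q)=\Lambda(x,r)$. Let $N_Q(t)$ be the number of particles added to $Q$ by time $t$. Its compensator is
\[
\hN_Q(t)=\int_0^t\sum_{z\in Q}\sum_{b\in A(v)}p_{z-b}\,h_{A(v)}(z)\,dv.
\]
Let $\xi\ge1$ be the least number such that, for all $Q$ and $t$,
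\begin{equation}\label{eq:xi}
N_Q(t)\le2\hN_Q(t)+\xi\Lambda(Q),\qquad \hN_Q(t)\le2N_Q(t)+\xi\Lambda(Q).
\end{equation}

\begin{lemma}\label{L:xi}
$\P(\xi>\lambda)\le Ce^{-c\lambda}$, uniformly in $L$.
\end{lemma}

\begin{proof}
For a counting process $N$ with continuous compensator $\hN$, and any $w>0$,
\begin{equation}\label{eq:expmart}
w^{N(t)}e^{-(w-1)\hN(t)}\quad\text{is a supermartingale.}
\end{equation}
Taking $w=e$ and $w=1/e$ shows that each inequality in \eqref{eq:xi}, with $\lambda$ in place of $\xi$, ever fails with probability at most $e^{-\lambda\Lambda(Q)/2}$. At most $Cm^{2d+1}$ cubes have $e^{\Lambda(Q)}\le m$, so we may sum over $Q$.
\end{proof}

The next estimate uses nothing about the randomness except \eqref{eq:xi}.

\begin{prop}\label{P:holder}
For all $a\in A(\infty)$ and $y\ne a$,
\[
U_{\tau_a,\infty}(y)\le C\xi\,|y-a|^\theta\Lambda(a,|y-a|).
\]
\end{prop}

\begin{proof}
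Fix $T<\infty$. Let $\kappa$ be the maximum of
\[
\frac{U_{\tau_a,T}(y)}{|y-a|^\theta\Lambda(a,|y-a|)}
\]
over $a\in A(T)$ and $y\ne a$. It is attained because $U_{\tau_a,T}\le T$. We must show that $\kappa\le C\xi$, and may assume $\kappa\ge1$. Fix a maximizing pair and put
\[
r=|y-a|,\qquad\Lambda=\Lambda(a,r),\qquad u=U_{\tau_a,T}(y)=\kappa r^\theta\Lambda.
\]
Let $\phi(v)=\max(v^{\theta/2},v^{(\theta+\alpha)/2})$. Maximality, with \eqref{eq:sub}, \eqref{eq:slow} and \eqref{eq:avg}, gives
\begin{align}
U_{\tau_b,T}(z)&\le Cu\,\phi(|z-b|/r)&&\text{for }b\in A(T)\cap B(a,2r),\label{eq:max1}\\
\nu_{\tau_a,T}(B(a,vr))&\le Cu\,\phi(v)(vr)^{d-\sigma}&&\text{for }vr\ge1.\label{eq:max2}
\end{align}
Let $s$ be a time at which $U_{\tau_a,s}(y)=u/2$.

\smallskip\noindent\emph{Step 1: by time $s$ there are many particles near $a$.}
Write $W=U_{\tau_a,s}$ and $\nu=\nu_{\tau_a,s}$. By \eqref{eq:sub} and \eqref{eq:max1}, for $M_1\ge2$,
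\[
\frac u2\le Cq_r*W(a)\le Cr^{-d}\sum_{z\in B(a,M_1r)}W(z)+CuM_1^{-\alpha}\phi(M_1).
\]
Fix $M_1$ so that the last term is at most $u/4$. Since $W(a)=0$, \eqref{eq:riesz} and the lower bound of Lemma~\ref{L:walk} give
\[
G_{M_1r}*\nu(a)=P_{M_1r}*W(a)\ge c_1u.
\]
Split the sum on the left into dyadic shells around $a$, and use \eqref{eq:max2} and Lemma~\ref{L:walk}. If $r\ge M_2$, the sites within distance $r/M_2$ contribute at most $Cu\phi(1/M_2)$. The sites beyond $M_2r$ contribute at most $Cu(M_1/M_2)^{\sigma+\alpha}\phi(M_2)$. Fix $M_2$ so that both are at most $c_1u/4$. At all other sites the kernel is at most $Cr^{\sigma-d}$ (if $r<M_2$ this holds at every site). Hence
\begin{equation}\label{eq:nubig}
\nu(B(a,M_2r))\ge c_2ur^{d-\sigma}=c_2\kappa r^\gamma\Lambda.
\end{equation}

The left side is the integrated rate at which particles of $B(a,M_2r)$ have children. For $M_3\ge2M_2$, children outside $B(a,M_3r)$ account for at most
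\[
C(M_2r)^d\sum_{|z-a|>M_3r}|z-a|^{-d-\alpha}W(z)\le CM_2^dM_3^{-\alpha}\phi(M_3)\,ur^{d-\alpha}.
\]
As $\alpha\ge\sigma$, we can fix $M_3$ so that this is at most half the right side of \eqref{eq:nubig}. The remainder is counted in $\sum\hN_Q(s)$, summed over the boundedly many dyadic cubes with side in $(r/2,r]$ that meet $B(a,M_3r)$. By \eqref{eq:xi} these cubes contain at least $(c\kappa r^\gamma-C\xi)\Lambda$ particles at time $s$. So either $\kappa\le C\xi$ and we are done, or
\begin{equation}\label{eq:many}
|A(s)\cap B(a,Cr)|\ge cr^\gamma.
\end{equation}

\smallskip\noindent\emph{Step 2: these particles stop the clock at $y$.}
Let $\eps$ be small. Consider the dyadic cubes that meet $B(y,\eps r)$ and whose side is the largest power of $2$ not exceeding $\max(1,\eps r)$. There are boundedly many, and they lie in $B(y,C\eps r)$. Let $s'$ be the first time in $[s,T]$ at which the aggregate meets one of them, or $T$ if there is none. Put $W'=U_{s,s'}$.

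If $s'>s$, each of these cubes is empty before $s'$. By \eqref{eq:many} and \eqref{eq:xi},
\[
cr^{\gamma-d-\alpha}\sum_{z\in Q}W'(z)\le\hN_Q(s')\le C_\eps\xi\Lambda.
\]
So in any case $\sum_{z\in B(y,\eps r)}W'(z)\le C_\eps\xi\Lambda r^{d+\theta}$. If $\eps^2r\ge1$, we apply \eqref{eq:sub} at $y$ with radius $\eps^2r$, and bound $W'$ outside $B(y,\eps r)$ by \eqref{eq:max1}. This gives
\[
W'(y)\le C_\eps\xi r^\theta\Lambda+C\eps^\alpha u.
\]
If $\eps^2r<1$ the same holds trivially, since $W'(y)$ is one term of the sum.

If $s'<T$, there is a particle $b\in A(s')$ with $|b-y|\le C\eps r$. Then \eqref{eq:max1} gives $U_{s',T}(y)\le C\eps^{\theta/2}u$. Altogether
\[
\frac u2=U_{s,T}(y)\le C_\eps\xi r^\theta\Lambda+C(\eps^\alpha+\eps^{\theta/2})u.
\]
Fixing $\eps$ small we get $u\le C\xi r^\theta\Lambda$, that is, $\kappa\le C\xi$.
\end{proof}

\begin{coro}\label{C:mass}
For all $x$ and $r\ge1$,
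\[
\nu_{0,\infty}(B(x,r))+\big|B(x,r)\cap A(\infty)\setminus A(0)\big|\le C\xi r^\gamma\Lambda(x,r).
\]
\end{coro}

\begin{proof}
It suffices to treat a dyadic cube $Q$ of side $r$ that meets $A(\infty)$. Let $a$ be a first particle in $Q$, and let $B=B(a,2\sqrt d\,r)$. By Proposition~\ref{P:holder}, \eqref{eq:avg} and \eqref{eq:sub},
\[
\nu_{\tau_a,\infty}(B)\le C\xi r^\gamma\Lambda(Q),\qquad \max_QU_{\tau_a,\infty}\le C\xi r^\theta\Lambda(Q).
\]
Since $\nu_{0,\tau_a}(Q)=0$, this bounds the first term. For the second, by \eqref{eq:xi} it suffices to bound $\hN_Q(\infty)$. We have $\hN_Q(\tau_a)\le\xi\Lambda(Q)$. After $\tau_a$, parents in $B$ contribute at most $\nu_{\tau_a,\infty}(B)$. Parents outside $B$ contribute at most $Cr^{-\alpha}\sum_QU_{\tau_a,\infty}\le C\xi r^{d-\alpha+\theta}\Lambda(Q)$, and $d-\alpha+\theta\le\gamma$.
\end{proof}

\begin{coro}\label{C:jumps}
Let $a\in A(0)$ and $\rho\ge1$. The expected number of jumps of length at least $\rho$ ever made from $a$ is at most $C\rho^{-\gamma}$.
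\end{coro}

\begin{proof}
Translate so that $a=0$. The expectation is $\sum_{|y|\ge\rho}p_y\,\E U_{0,\infty}(y)$. Proposition~\ref{P:holder} with $L=|y|$ gives $\E U_{0,\infty}(y)\le C|y|^\theta$, and $\theta-\alpha=-\gamma$.
\end{proof}

\subsection{From the odometer to the diameter}

For $a\in A(0)$ and $\rho\ge1$, the \emph{$\rho$-cluster} of $a$ consists of $a$ and of all later particles descended from it through jumps shorter than $\rho$. We now use the assumption $\theta<1$.

\begin{lemma}\label{L:cluster}
The $\rho$-cluster $\cC$ of $a$ satisfies $\P(\cC\not\subset B(a,\lambda\rho))\le C\exp(-\lambda^c)$. All moments of $\diam\cC/\rho$ and of $\nu_{0,\infty}(\cC)/\rho^\gamma$ are bounded, uniformly in $\rho$ and $A(0)$.
\end{lemma}

\begin{proof}
Let $a=0$. The second claim follows from the first and Corollary~\ref{C:mass} with $L=\rho$. For the first we may assume that $\lambda$ is large. Take $L=\lambda\rho$ and $\eta=\lambda^{(1-\theta)/3}$. Call a particle \emph{new} if it is $0$ or is not in $A(0)$. Below, $\ell$ and $\ell'$ run over the powers of $2$ in $[1,\rho)$. Let $\zeta$ be the first time at which one of the following fails:
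\begin{itemize}
\item the clock $w(t)=\int_0^t\max_{B(0,(3+\sqrt d)L)}h_{A(v)}\,dv$ is at most $\eta L^\theta$;
\item for each $\ell$, every dyadic cube of side $\ell$ meeting $B(0,L)$ contains at most $\eta\ell^\gamma\log(eL/\ell)$ new particles.
\end{itemize}
By \eqref{eq:sub}, \eqref{eq:avg} and Proposition~\ref{P:holder}, $w(\infty)\le C\xi L^\theta$. With Corollary~\ref{C:mass} this gives $\P(\zeta<\infty)\le Ce^{-c\eta}$.

An \emph{$\ell$-jump} is a jump from a new particle with length in $[\ell,2\ell)$. Until $\zeta$, each cube of side $\ell$ meeting $B(0,L)$ makes $\ell$-jumps at rate at most $C\eta\ell^{-\theta}\log(eL/\ell)\,w'(t)$. Fix such cubes $Q_1,\dots,Q_k$. Consider the counting process that waits for an $\ell$-jump from $Q_1$, then for one from $Q_2$, and so on. Its compensator at time $\zeta$ is at most
\[
\beta_\ell=C\eta^2(L/\ell)^\theta\log(eL/\ell).
\]
By \eqref{eq:expmart}, for $k\ge\beta_\ell$,
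\begin{equation}\label{eq:chain}
\P(Q_1,\dots,Q_k\text{ make $\ell$-jumps in this order by time }\zeta)\le(e\beta_\ell/k)^k.
\end{equation}

Suppose now that $\zeta=\infty$ and $\cC\not\subset B(0,L)$. Follow a line of descent in $\cC$ from $0$ until it first leaves $B(0,L)$, and let $k_\ell$ be its number of $\ell$-jumps. Let $Z$ be a large constant. If $k_\ell\le Z\beta_\ell$ for all $\ell$, the total length of the line is at most
\[
2Z\sum_\ell\ell\beta_\ell\le CZ\eta^2\lambda^{\theta-1}\log(e\lambda)\,L<L,
\]
once $\lambda$ is large in terms of $Z$. This is impossible. So if $\ell$ maximizes $k_\ell/\beta_\ell$, then $k:=k_\ell>Z\beta_\ell$.

Let $\ell z_i$ be the corner of the cube from which the $i$th $\ell$-jump of the line is made, and let $z_0=0$. Since $\log(1+x)$ is subadditive,
\begin{align*}
\sum_{i=1}^k\log(1+|z_i-z_{i-1}|)&\le Ck+\sum_{\ell'}k_{\ell'}\log\Big(1+\frac{2\ell'}\ell\Big)\\
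&\le Ck+k\sum_{\ell'}\frac{\beta_{\ell'}}{\beta_\ell}\log\Big(1+\frac{2\ell'}\ell\Big)\le Ck.
\end{align*}
The last sum is bounded because $\beta_{\ell'}/\beta_\ell\le(\ell/\ell')^\theta(1+|\log(\ell/\ell')|)$ and $0<\theta<1$. As $\sum_z(1+|z|)^{-d-1}<\infty$, at most $C^k$ sequences $(z_i)$ satisfy this bound, with $C$ independent of $Z$. For large $Z$, \eqref{eq:chain} therefore bounds the probability of our event by
\[
\sum_\ell\sum_{k>Z\beta_\ell}C^k(e/Z)^k\le Ce^{-c\eta}.\qedhere
\]
\end{proof}

From now on $A(0)=\{0\}$. A \emph{$\rho$-root} is either the origin or a particle that arrived by a jump of length at least $\rho$. The $\rho$-clusters of the $\rho$-roots partition $A(\infty)$. The partition becomes finer as $\rho$ decreases. By the strong Markov property, Corollary~\ref{C:jumps} and Lemma~\ref{L:cluster} apply to each particle, conditionally on the past at its arrival. In particular, the number $\cN_\rho(n)$ of $\rho$-roots in $A_n$ satisfies
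\begin{equation}\label{eq:roots}
\E\cN_\rho(n)\le1+Cn\rho^{-\gamma}.
\end{equation}

\begin{lemma}\label{L:radius}
For $\lambda\ge1$ we have $\P(A_n\not\subset B(0,\lambda n^{1/\gamma}))\le C\lambda^{-\gamma/2}$. For every $T$,
\[
\lim_{M\to\infty}\ \sup_{R\ge1}\ \P\big(\tau(\lceil MR^\gamma\rceil)\le TR^\theta\big)=0.
\]
\end{lemma}

\begin{proof}
Let $\rho=\sqrt\lambda\,n^{1/\gamma}$. By \eqref{eq:roots}, except with probability $C\lambda^{-\gamma/2}$, the set $A_n$ lies in the $\rho$-cluster of the origin. Now apply Lemma~\ref{L:cluster}.

If $A_n\subset B(0,\lambda n^{1/\gamma})$, then $\capa A_j\le C(\lambda n^{1/\gamma})^{d-\sigma}$ for $j\le n$, by \eqref{eq:sub}. If also $\sum_{j<n}E_j\ge n/2$, then $\tau(n)\ge c\lambda^{\sigma-d}n^{\theta/\gamma}$. Take $n=\lceil MR^\gamma\rceil$, and let first $M$ and then $\lambda$ tend to infinity.
\end{proof}

\section{The continuum limit}\label{sec:limit}

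We take $L=R$ and write $\xi^R$ for the corresponding $\xi$. Let $\nu^R_t$ be the image of $R^{-\gamma}\nu_{0,R^\theta t}$ under $z\mapsto z/R$. Let $e^R_t$ be its time derivative, which is the image of $R^{\sigma-d}e_{A(R^\theta t)}$. Put
\[
h^R_t(x)=h_{A(R^\theta t)}(\lfloor Rx\rfloor),\qquad U^R_t=\int_0^th^R_s\,ds.
\]

\subsection{Tightness}

\begin{lemma}\label{L:tight}
Every sequence $R\to\infty$ has a subsequence along which $(K^R,\mu^R,\nu^R,\Pi^R,\xi^R)$ converges in law to some $(K,\mu,\mu,\Pi,\xi)$. In any such limit $\mu$ is continuous and (C1) holds. Each $K_t$ has upper Minkowski dimension at most $\gamma$, and $K$ can jump only at times of points of $\Pi$.
\end{lemma}

\begin{proof}
Fix $T$. By Lemma~\ref{L:radius} there are $M$ and $M'$ such that, with probability as close to $1$ as we wish and uniformly in $R$, the aggregate at time $TR^\theta$ has fewer than $n=\lceil MR^\gamma\rceil$ particles and lies in $B(0,M'R)$.

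\emph{The measures.} On this event $\nu^R$ is supported in $B(0,M')$, and by \eqref{eq:sub} it is Lipschitz in total variation with constant $C(M')^{d-\sigma}$. So $\nu^R$ is tight, with continuous limits. Let $f$ be bounded by $1$ and $1$-Lipschitz. The sum of $R^{-\gamma}f(a/R)$ over all jumps so far, $a$ being the parent, differs from $\int f\,d\nu^R_t$ by a martingale. Stopped at the $n$th particle, this martingale has variance at most $nR^{-2\gamma}\to0$. Replacing parents by children changes the sum by at most $R^{-\gamma}(\eps n+2\cN_{\eps R}(n))$. By \eqref{eq:roots} and Doob's inequality, $\int f\,d(\mu^R_t-\nu^R_t)\to0$ in probability, uniformly on $[0,T]$.

\emph{The jumps.} Until the $n$th particle, points of $\Pi^R$ with $|x-a|\ge\eps$ arrive at rate at most $CM\eps^{-\alpha}$. Hence $\Pi^R$ is tight. In any limit such points are finite in number on $[0,T]$, occur at distinct positive times, and almost surely avoid any fixed time. The variables $\xi^R$ are tight by Lemma~\ref{L:xi}. Pass to a subsequence along which $(\mu^R,\nu^R,\Pi^R,\xi^R)$ converges.

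\emph{The sets.} Let $K_t^{R,\eps}$ consist of $0$ and the points $x$ with $(s,a,x)\in\Pi^R$, $s\le t$ and $|x-a|\ge\eps$. Define $K^\eps_t$ in the same way from $\Pi$. For all but countably many $\eps$ we have $K^{R,\eps}\to K^\eps$ jointly with the rest, and we use only such $\eps$. Put $\eps^+=\eps\log^C(1/\eps)$. If $C$ is large, Lemma~\ref{L:cluster} shows that an $\eps R$-cluster leaves the ball of radius $\eps^+R$ around its root with probability at most $C\eps^{\gamma+1}$. Each particle arrives no earlier than its root. So by \eqref{eq:roots}, except with probability $C_M\eps$, the Hausdorff distance satisfies
\begin{equation}\label{eq:approx}
d_H(K^R_t,K^{R,\eps}_t)\le\eps^+\qquad\text{for all }t\le\tau(n)/R^\theta.
\end{equation}

Let $\Omega_M=\{\mu_T(\R^d)<M\}$. Passing to the limit in \eqref{eq:approx} and \eqref{eq:roots}, for $\eps'<\eps$,
\[
\P\Big(\Omega_M,\ \sup_{t\le T}d_H(K_t^{\eps'},K_t^\eps)>\eps^+\Big)\le C_M\eps,\qquad \E\big(|K^\eps_T|;\Omega_M\big)\le C_M\eps^{-\gamma}.
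\]
Define $K$ by (C1). Let $\eps'\to0$ and apply the Borel--Cantelli lemma along $\eps_k\in[2^{-k},2^{1-k}]$. Almost surely, for all large $k$,
\[
\sup_{t\le T}d_H(K_t,K_t^{\eps_k})\le\eps_k^+,\qquad |K_T^{\eps_k}|\le k^2\eps_k^{-\gamma}.
\]
Thus $K$ is compact valued and is a uniform limit of the step processes $K^{\eps_k}$, and the claims about its jumps and its dimension follow. Finally, $K^R$ and $K$ are uniformly approximated in probability by $K^{R,\eps}$ and $K^\eps$, which gives $K^R\to K$ jointly with the rest \cite[Theorem 3.2]{Bi}.
\end{proof}

By Skorokhod's representation we assume from here on that the convergence is almost sure. Note that $\supp\mu_t\subset K_t$, by right continuity of $K$. Corollary~\ref{C:mass} passes to the limit as
\begin{equation}\label{eq:frost}
\mu_t(B(x,r))\le C\xi r^\gamma\log(e+r+1/r+|x|)\qquad\text{for all }t,\ x\text{ and }r>0.
\end{equation}

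\subsection{Limits of the odometer}

\begin{lemma}\label{L:odolimit}
The function $U_t=t-g*\mu_t$ is continuous in $(t,x)$, and $U^R\to U$ locally uniformly. Moreover $U_t=\int_0^th_{K_s}\,ds$, and (C2) holds.
\end{lemma}

\begin{proof}
By \eqref{eq:odo} and $\gamma=\theta+d-\sigma$,
\[
U^R_t(x)=t-\int R^{d-\sigma}G(\lfloor Rx\rfloor-Rz)\,\nu^R_t(dz).
\]
By Lemma~\ref{L:walk} the kernel converges to $g(x-z)$, uniformly on $|x-z|\ge\delta$. By Corollary~\ref{C:mass}, summed over dyadic shells, the region $|x-z|\le2\delta$ contributes at most $C\xi^R\delta^\theta\log(e+|x|+1/\delta)$ for large $R$. The same holds for $g*\mu_t$, by \eqref{eq:frost}. This proves the first sentence.

Let $s<t$. In the limit $0\le U_t-U_s\le t-s$. Also $U_t=U_s$ on $K_s$. Indeed, any $x\in K_s$ is a limit of points $x_R\in K^R_{s_R}$ with $s_R\to s$, and $U^R_t(x_R)=U^R_{s_R}(x_R)$. Hence the measure
\[
m=(\mu_t-\mu_s)/(t-s)
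\]
is supported on $K_t$, and its potential is at most $1$ everywhere and equal to $1$ on $K_s$. In particular $m$ has finite energy. We get $g*e_{K_s}\le g*m$ on $K_s$, and $g*m\le g*e_{K_t}$ $m$-almost everywhere. By the domination principle both inequalities hold everywhere. In other words,
\[
h_{K_t}\le\frac{U_t-U_s}{t-s}\le h_{K_s}.
\]
Summing over a fine partition of $[0,t]$ gives $U_t=\int_0^th_{K_s}\,ds$. So $\mu_t$ and $\int_0^te_{K_s}\,ds$ have the same potential, and are equal. Finally $0\in K_0$, so $U_t(0)=0$. This says that $g*\mu_t(0)=t$, and so $\mu_t\ne0$.
\end{proof}

\begin{lemma}\label{L:hm}
Almost surely, for all but countably many $t$, we have $h^R_t\to h_{K_t}$ almost everywhere and $e^R_t\to e_{K_t}$ weakly.
\end{lemma}

\begin{proof}
Let $t>0$ be a continuity point of the monotone function $s\mapsto\int h_{K_s}(x)e^{-|x|}dx$. Then $s\mapsto h_{K_s}(x)$ is continuous at $t$ for almost every $x$. The functions $s\mapsto U^R_s(x)$ are concave and converge, so for such $x$ their right derivatives at $t$ converge to $h_{K_t}(x)$.

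The measures $e^R_t$ have bounded supports and masses. Let $e$ be a weak limit point. Integrating $h_A=1-G*e_A$ against test functions gives $1-g*e=h_{K_t}$ almost everywhere, so $e=e_{K_t}$.
\end{proof}

\subsection{Limits of the jumps}

\begin{lemma}\label{L:comp}
Property (C3) holds.
\end{lemma}

\begin{proof}
Let $f$ be continuous with compact support in $E$, and write $[x]=\lfloor Rx\rfloor/R$. Put
\[
F^R(s,x)=\int f(s,a,[x])\,R^{d+\alpha}p_{R([x]-a)}\,\mu^R_s(da).
\]
Since $\theta+\gamma=\alpha$, the definition of the process says that
\[
Y^R_t=\int_{s\le t}f\,d\Pi^R-\int_0^t\!\!\int F^R(s,x)h^R_s(x)\,dx\,ds
\]
is a martingale. Its variance is at most $C_f\,\E\mu^R_t(B(0,C_f))$, which is bounded in $R$ by Corollary~\ref{C:mass}.

The functions $F^R$ have a common compact support and converge uniformly to $\int f(s,a,x)J(x-a)\,\mu_s(da)$. By Lemma~\ref{L:hm} and bounded convergence, $Y^R_t$ converges for each fixed $t$, almost surely and hence in $L^1$, to
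\[
Y_t=\int_{s\le t}f\,d\Pi-\int_0^t\!\!\iint f(s,a,x)J(x-a)h_{K_s}(x)\,\mu_s(da)\,dx\,ds.
\]
Let $\Psi$ be a bounded continuous function of finitely many integrals of test functions supported before time $s$. The identity $\E[\Psi(\Pi^R)(Y^R_t-Y^R_s)]=0$ for $t>s$ then passes to the limit. By (C1) and (C2), $K$ and $\mu$ are adapted to the filtration of $\Pi$. So $Y$ is a martingale in that filtration, which is (C3).
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem~\ref{T:limit}]
Convergence along subsequences and clause (\ref{c:eq}) are Lemmas \ref{L:tight}, \ref{L:odolimit} and \ref{L:comp}. Clause (\ref{c:hm}) is Lemma~\ref{L:hm}. Note that $\capa K_t>0$ for all $t>0$, by (C2).

For clause (\ref{c:dim}), the upper bound is in Lemma~\ref{L:tight}. The lower bound is the mass distribution principle, applied to the non-zero measure $\mu_t$ with \eqref{eq:frost}.

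For clause (\ref{c:past}), we have seen that $g*\mu_T(0)=T$. We have also seen that $g*\mu_t\ge g*\mu_T-(T-t)$, with equality on $K_t\supset\supp\mu_t$. By the domination principle, any potential majorizing the right side also majorizes $g*\mu_t$.

Next, $\bigcap_{s>t}\supp\mu_s\subset\bigcap_{s>t}K_s=K_t$. Conversely, let $s>t$, and suppose that $x\in K_t$ lies outside $F=\supp(\mu_s-\mu_t)$. The function $W=U_s-U_t\ge0$ is harmonic for $X$ outside $F$, vanishes at $x$, and tends to $s-t>0$ at infinity. If $X$ is stable this is impossible, since $X$ can leave a small ball around $x$ by an arbitrarily long jump. If $X$ is Brownian, then $F$ has dimension at most $\gamma<d-1$. So its complement is connected, and the strong minimum principle is violated. Hence $K_t\subset\supp\mu_s$.

For clause (\ref{c:n}), the mass $\mu_t(\R^d)=\int_0^t\capa K_s\,ds$ is continuous, strictly increasing and unbounded. So $\tau(n)/R^\theta\to t_1$. The time $t_1$ is predictable and the compensator of $\Pi$ is continuous in time, so almost surely $\Pi$ has no point at time $t_1$. Then $K$ is continuous at $t_1$, and the claim follows.

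Finally, let $R$ be random and independent of the aggregate, with $\log R$ uniform on $[N,2N]$, and let $N\to\infty$. All our estimates are uniform in $R$, so the proofs above apply unchanged. Replacing $R$ by $\lambda R$ changes the law by at most $|\log\lambda|/N$ in total variation. Every limit point is therefore invariant under scaling.
\end{proof}

\section{The harmonic measure is thinner}\label{sec:drop}

Fix $n$. Given the whole history of the aggregate, choose $j$ uniformly from $\{1,\dots,n\}$ and then choose $a$ according to $\hm_j$. Shannon entropy $\sH$ and mutual information $\sI$ refer to this choice only, so they are random variables. Let $\cC_\rho$ be the $\rho$-cluster containing $a$. For a set $\cC$ put
\[
m(\cC)=\sum_{j\le n}\hm_j(\cC),
\]
so that $a\in\cC$ with probability $m(\cC)/n$. Since $\nu_{0,\infty}=\sum_jE_j\hm_j$, the quantity $m(\cC)$ is at most the conditional expectation of $\nu_{0,\infty}(\cC)$ given the sequence of particles and parents. By Jensen's inequality and Lemma~\ref{L:cluster}, every $\rho$-cluster satisfies
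\begin{equation}\label{eq:m2}
\E\big(m(\cC)^2\,\big|\,\text{the past at the arrival of its root}\big)\le C\rho^{2\gamma}.
\end{equation}

\begin{lemma}\label{L:info}
There are constants $M\ge2$ and $c>0$ such that $\E\,\sI(j;\cC_{\rho/M}\mid\cC_\rho)\ge c$ whenever $M\le\rho\le n^{1/\gamma}$.
\end{lemma}

\begin{proof}
Let $\rho'=\rho/M$, and let $\delta$ be small. For a $\rho$-cluster $\cC$ rooted in $A_n$, let $j_\cC$ be the first $k\le n$ with $\sum_{i\le k}\hm_i(\cC)\ge\delta\rho^\gamma$, or $n$ if there is none. Let $\cC^-$ be the union of the $\rho'$-clusters in $\cC$ that meet $A_{j_\cC}$.

Condition on the past at the arrival of the root of $\cC$. Given the first $i$ particles, the parent of the next has law $\hm_i$. Hence
\[
\E|\cC\cap A_{j_\cC}|\le1+\E\sum_{i<j_\cC}\hm_i(\cC)\le1+\delta\rho^\gamma.
\]
Whether a particle belongs to $\cC\cap A_{j_\cC}$ is known when it arrives. So by Corollary~\ref{C:jumps}, the expected number of $\rho'$-roots in $\cC^-$ is at most $1+C(1+\delta\rho^\gamma)(\rho')^{-\gamma}$. Applying \eqref{eq:m2} at the arrival of each of them,
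\[
\E\,m(\cC^-)\le C(M^{-\gamma}+\delta)\rho^\gamma.
\]

Call $\cC$ \emph{good} if $2m(\cC^-)<m(\cC)\le\lambda\rho^\gamma$. By \eqref{eq:roots}, the expected number of $\rho$-roots in $A_n$ is at most $Cn\rho^{-\gamma}$. With the last display and \eqref{eq:m2}, we get
\[
\E\sum_{\cC\text{ not good}}m(\cC)\le C(M^{-\gamma}+\delta+\lambda^{-1})\,n.
\]
Fix $M$, $\delta$ and $\lambda$ so that this is at most $n/2$. Then $\cC_\rho$ is good with probability at least $\frac12$.

Let $\cC$ be good. Since $m(\cC^-)<m(\cC)$ we have $j_\cC<n$, so the threshold $\delta\rho^\gamma$ was reached. Given $a\in\cC$, the event $\{j\le j_\cC\}$ therefore has probability at least $\delta/\lambda$. It implies the event $\{a\in\cC^-\}$, which is determined by $\cC_{\rho'}$ and has probability at most $\frac12$. The mutual information of the indicators of these two events is then at least $(\delta/\lambda)\log2$. Hence so is $\sI(j;\cC_{\rho'}\mid\cC_\rho=\cC)$.
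\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:drop}]
The partitions into clusters are nested. So the chain rule and Lemma~\ref{L:info}, applied with $\rho=rM,rM^2,\dots$, give
\[
\E\,\sI(j;\cC_r)\ge c\log(n^{1/\gamma}/r)-C.
\]
By \eqref{eq:roots} and Jensen's inequality,
\[
\E\,\sH(\cC_r)\le\log\E\cN_r(n)\le\gamma\log(n^{1/\gamma}/r)+C.
\]
Tile $\Z^d$ by cubes of side $\max(1,\lfloor r/\sqrt d\rfloor)$, and let $Q$ be the tile containing $a$. A cluster $\cC$ meets at most $C(1+\diam\cC/r)^d$ tiles. By Lemma~\ref{L:cluster}, \eqref{eq:m2} and the Cauchy--Schwarz inequality,
\[
\E\,\sH(Q\mid\cC_r)\le\frac1n\,\E\cN_r(n)\cdot Cr^\gamma\le C.
\]
Tiles have diameter at most $r$, so
\[
\frac1n\sum_{j=1}^nH_r(\hm_j)\le\sH(Q\mid j)\le\sH(\cC_r)-\sI(j;\cC_r)+\sH(Q\mid\cC_r).
\]
Taking expectations gives \eqref{eq:drop}.

For the limit, take $n=\lfloor R^\gamma\rfloor$ and $r=\eps R$. Since the $E_j$ have mean $1$ and are independent of the $\hm_j$, the left side of \eqref{eq:drop} equals
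\[
\frac{R^\gamma}n\,\E\int_0^{\tau(n+1)/R^\theta}e^R_t(\R^d)\,H_\eps\big(e^R_t/e^R_t(\R^d)\big)\,dt.
\]
Balls are closed, so the non-negative functional $H_\eps$ is lower semicontinuous under weak convergence. By Lemma~\ref{L:hm} and Fatou's lemma,
\[
\E\int_0^{t_1}\!\!\int\log\frac{\capa K_t}{e_{K_t}(B(x,\eps))}\,e_{K_t}(dx)\,dt\le(\gamma-c)\log\frac1\eps+C.
\]
Divide by $\log(1/\eps)$, let $\eps\to0$, and use Fatou's lemma once more.
\end{proof}

\end{document}
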